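\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{Def}{Definition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\rV}{\mathrm V}
\newcommand{\rE}{\mathrm E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Zgh}{Z_{\mathrm{gh}}}

\begin{document}

\title{The Ghost Central Charge of Random Delaunay Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
David and Eynard proposed that the determinant defining their model of random Delaunay triangulations is a discrete version of Polyakov's Faddeev--Popov determinant. The perturbative test carried out by David and Scott on isoradial triangulations gave a central charge $-2$ instead of $-26$.

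We prove the proposal in the following form, in every genus. Draw $N$ independent points from the area measure of a smooth metric $g$, and average the logarithm of the density of the model at these points. After subtraction of a sequence which depends only on the genus, this average converges to the logarithm of the ghost partition function of $g$.

The limit contains the Liouville action with central charge $c=-26$. It also contains the dependence on the moduli, which in genus at least two is the value at $2$ of the Selberg zeta function. On the sphere, its bi-local second variation is the kernel of David and Scott with $c=-26$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Purpose and motivation}

In Polyakov's theory of two-dimensional gravity \cite{Po}, fixing the conformal gauge produces a Jacobian, the Faddeev--Popov determinant. It is the partition function of the ghost system, a conformal field theory of central charge $-26$. This number determines the coupling of Liouville gravity and the critical dimension of the bosonic string.

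David and Eynard \cite{DE} found a finite-dimensional counterpart of this change of variables. They start from Lebesgue measure on the intersection angles of the circumcircles of a Delaunay triangulation. In terms of the positions of the vertices, its density is the reduced determinant ${\det}'\mathcal D$ of a discrete K\"ahler operator. They proposed that this is a discrete Faddeev--Popov determinant. David and Scott \cite{DS} tested the proposal by deforming an isoradial triangulation in two distant regions. They found the interaction kernel of a theory with central charge $-2$, and asked whether $-26$ can be recovered from the model.

We show that it can. To evaluate the determinant on a smooth metric, we use a random lattice sampled from that metric, in the spirit of \cite{CFL}. This procedure applies to every metric, and it respects the M\"obius invariance of the model exactly. It gives the whole ghost partition function, without any expansion around a flat geometry.

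\subsection{The concepts}

\subsubsection{The measure on Delaunay triangulations}

Let $\Sigma$ be a closed oriented surface with Euler characteristic $\chi$. We represent a conformal structure by a metric $\hat g$ of constant curvature $k\in\{1,0,-1\}$, of unit area if $k=0$. Its area measure is $d\hat v$. On Teichm\"uller space, $d\mathfrak m$ denotes the unit mass for the sphere, $d^2\tau/(\operatorname{Im}\tau)^2$ for the torus, and the Weil--Petersson volume otherwise.

A generic configuration $(z_1,\dots,z_N)\in\Sigma^N$ has a Delaunay triangulation, constructed in the universal cover. We write $\rV$ and $\rE$ for its vertices and edges. If the edge $e=(u,v)$ has north and south vertices $n$ and $s$, put
\[
y_e+\mathrm i\theta_e=\log\left(-\frac{(z_u-z_n)(z_v-z_s)}{(z_u-z_s)(z_v-z_n)}\right).
\]
Up to sign, $\theta_e$ is the intersection angle of the two circumcircles. The shears $y_e$ sum to zero around each vertex.

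\begin{Def}\label{def:mu}
The measure $\mu_N$ on pairs (conformal structure, configuration) is
\[
d\mu_N=\prod_e dy_e\ \prod_v\delta\Big(\sum_{e\ni v}y_e\Big)\times d\,\mathrm{Haar}.
\]
The last factor is Haar measure along the orbits of the M\"obius group for the sphere, and of the translations for the torus. It is absent in higher genus.
\end{Def}

On the sphere this is the David--Eynard measure. Indeed $y_e+\mathrm i\theta_e$ is holomorphic in the points, so shears and angles have the same Jacobian. By \cite{DE}, with $\mathcal D$ normalised as in \cite{DS},
\begin{equation}\label{DEmeasure}
d\mu_N=\mathrm{const}\cdot2^{-N}\,\frac{{\det}'\mathcal D}{|z_1-z_2|^2|z_2-z_3|^2|z_3-z_1|^2}\ \prod_{v=1}^Nd^2z_v ,
\end{equation}
where ${\det}'$ omits the rows and columns $1,2,3$. In every genus the $y_e$ are the shear coordinates of a hyperbolic surface with $N$ cusps, and their Lebesgue measure is proportional to its Weil--Petersson volume \cite{Pe,CDE}.

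\subsubsection{The ghost partition function}

Let $\Delta\ge0$ denote the Laplace--Beltrami operator. For $g=e^{2\sigma}\hat g$, the ghost partition function relative to $d\mathfrak m$ is, up to a constant depending on the genus \cite{Po,DP,GRV},
\begin{equation}\label{Zgh}
\Zgh(g)=Z_0(\hat g)\,\exp\Big(-\frac{26}{24\pi}S_L(\sigma)\Big),\qquad
S_L(\sigma)=\int_\Sigma\big(|\nabla\sigma|^2+2k\sigma\big)\,d\hat v .
\end{equation}
Here $S_L$ is the Liouville action, and $Z_0(\hat g)=|{\det}'_\zeta(\Delta_{\hat g}-2k)|$ is a zeta-regularised determinant without zero modes. It is a constant on the sphere and equals $\operatorname{Im}\tau\,|\eta(\tau)|^4$ on the torus. In higher genus it is a constant times the Selberg zeta value $Z_{\mathrm{Sel}}(2)$ \cite{Sa}.

\subsubsection{The effective action of a metric}

\begin{Def}
Let $g$ be a smooth metric of unit area, with area measure $dv_g$. Set
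\[
J_N=\frac{d\mu_N}{d\mathfrak m\,\prod_vdv_g(z_v)},\qquad
\mathcal F_N(g)=\int_{\Sigma^N}\log J_N\ \prod_vdv_g(z_v).
\]
\end{Def}

Thus $-\mathcal F_N(g)$ is the relative entropy of $N$ independent points with respect to the model, at fixed conformal structure.

\subsection{The main results}

\subsubsection{Convergence to the ghost partition function}

\begin{Thm}\label{main}
There are an absolute constant $a$, and constants $b_\chi$ depending only on the genus, such that for every closed oriented surface and every smooth metric $g$ of unit area,
\[
\mathcal F_N(g)=N\log N+aN-\frac{13}{6}\chi\log N+b_\chi+\log\Zgh(g)+o(1)
\qquad(N\to\infty).
\]
\end{Thm}

\subsubsection{An exact formula for the density}

On a simply connected piece of $(\Sigma,\hat g)$, the solutions of $\nabla^2u+ku\hat g=0$ form a three-dimensional space $\cP$. They are the affine functions if $k=0$, and the restrictions of linear functions to the sphere or the hyperboloid otherwise. Let $S$ be the space of continuous functions which belong to $\cP$ on each geodesic Delaunay triangle. It has a basis $(\phi_v)$ with $\phi_v(z_w)=\delta_{vw}$. In this basis, let $Q_m$ and $M$ be the matrices of the forms $\int(|\nabla u|^2+mu^2)$ and $\int u^2$. Set
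\[
H=Q_{-2k},\qquad \Det H=\lim_{s\to0}\frac{|\det(H+sM)|}{|s|^{\dim\ker H}} .
\]
For a face $f$ of circumradius $R_f$, let $q_f$ be the geodesic curvature of its circumcircle. It equals $\cot R_f$, $1/R_f$ or $\coth R_f$ for $k=1,0,-1$.

\begin{Thm}\label{exact}
There is a constant $C_\chi$ such that
\[
d\mu_N=C_\chi\,2^{-N}\,\Det H\ \prod_fq_f\ \ d\mathfrak m\,\prod_vd\hat v(z_v).
\]
On the sphere we assume here that all $R_f\le\pi/4$.
\end{Thm}

\subsubsection{Central charge and critical dimension}

The first consequence of Theorem~\ref{main} is the bi-local formula sought in \cite{DS}. Let $g=e^{2\varphi}|dz|^2$ be a smooth metric of unit area on the Riemann sphere. Let $\beta_1,\beta_2$ be smooth complex functions with disjoint compact supports in $\mathbb C$, and put
\[
\beta=\epsilon_1\beta_1+\epsilon_2\beta_2,\qquad
g_{\underline\epsilon}=e^{2\varphi}\,\frac{|dz+\beta\,d\bar z|^2}{1-|\beta|^2}.
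\]
Replacing $g$ by $g_{\underline\epsilon}$ amounts to moving the points by the quasiconformal map with Beltrami coefficient $\beta$, and performing all the flips which the Delaunay condition requires.

\begin{Cor}\label{ope}
With $c=-26$,
\[
\frac{\partial^2}{\partial\epsilon_1\partial\epsilon_2}\Big|_{\underline\epsilon=0}\ \lim_{N\to\infty}\big(\mathcal F_N(g_{\underline\epsilon})-\mathcal F_N(g)\big)
=\frac{c}{\pi^2}\operatorname{Re}\iint\frac{\beta_1(x_1)\beta_2(x_2)}{(x_1-x_2)^4}\,d^2x_1\,d^2x_2 .
\]
\end{Cor}

\begin{Cor}\label{critical}
Multiply $e^{\mathcal F_N(g)}\,d\mathfrak m$ by the partition function $({\det}'_\zeta\Delta_g)^{-d/2}$ of $d$ continuum free bosons, and divide by $N^{N-13\chi/6}e^{aN}$. The limiting density is independent of the conformal factor if and only if $d=26$. In genus at least two it then gives, up to a constant, the Polyakov string measure $Z_{\mathrm{Sel}}(2)\,Z'_{\mathrm{Sel}}(1)^{-13}\,d\mathfrak m$.
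\end{Cor}

\subsection{Plan of the paper}

Section~\ref{sExact} proves Theorem~\ref{exact}. Section~\ref{sFE} compares the discrete and continuous massive Green's functions. Section~\ref{sSampling} expands the mean of a local functional in derivatives of the sampling density. Section~\ref{sUniform} contains the main estimate, which controls the scales between the mesh and the size of the surface.

In Section~\ref{sLimit} we sum over these scales. This gives an expansion of $\mathcal F_N$ in which the term in $\log N$ and the factor $Z_0$ are explicit, while the local terms are unknown. Scaling and M\"obius invariance then determine the local terms. Section~\ref{sDiscussion} discusses the result and related work. Three technical proofs are placed in the appendices.

\section{The density of the measure}\label{sExact}

\subsection{The operator $H$}\label{ssH}

Let $\nu_0\le\nu_1\le\cdots$ be the eigenvalues of $\Delta$, and $\nu^S_j$ those of $Q_0$ relative to $M$. By the min--max principle $\nu_j^S\ge\nu_j$. Hence $H$ is positive definite for $k=-1$, and its kernel consists of the constants for $k=0$.

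On the sphere, $S$ contains the three linear functions, whose eigenvalue is $2$, and $\nu_4^S\ge6$. On a face with circumcentre $o_f$ we have $\sum_v\phi_v=\cos d(\cdot,o_f)/\cos R_f$. If all $R_f\le\pi/4$, the Rayleigh quotient of this function is at most $1$. So $\nu_0^S\le1$, and $\ker H$ consists exactly of the linear functions.

Write $\sn\ell=\sin\ell,\ \ell,\ \sinh\ell$ for $k=1,0,-1$. For an edge of length $\ell_e$, put $c_e=2\sn(\ell_e/2)$ and $x_e=\log c_e$. The shear $y_e$ is the alternating sum of $x$ over the four edges surrounding $e$. If the $x_e$ vary freely, the triangles glue to a surface with cone angles $\Theta_v$. A dot denotes a first variation. Versions of the next formula appear in \cite{BPS,IL}.

\begin{lemma}\label{angle}
If $\dot x_{vw}=(u_v+u_w)/2$ for every edge, then $\dot\Theta=-Hu$.
\end{lemma}

\begin{proof}
Work on one face $f$, and let $u\in\cP$ interpolate the $u_v$. There is an infinitesimal M\"obius transformation with dilation rate $u$. It changes the $x_e$ as prescribed and preserves angles. It bends the side $e$ into an arc of geodesic curvature $\partial_nu$, the outward normal derivative.

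The distance $j$ from this arc to its chord solves $j''+kj=-\partial_nu$ and vanishes at both ends. Since $\phi_v''+k\phi_v=0$ along $e$, the angle between arc and chord at $v$ is $\int_e\phi_v\partial_nu$. The angle at $v$ of the geodesic triangle therefore varies by
\[
-\int_{\partial f}\phi_v\,\partial_nu=-\int_f(\nabla\phi_v\cdot\nabla u-2k\phi_vu).
\]
Sum over the corners at $v$.
\end{proof}

\subsection{Edge lengths and positions}

Consider a finite complex of real vector spaces, each with a volume element. It induces a ratio of a volume on its odd cohomology to a volume on its even cohomology. This is its torsion $\operatorname{tor}$, and it is multiplicative in short exact sequences \cite{Mi}. For any geodesic triangulation, possibly with loops and multiple edges, consider two complexes in degrees $0,1,2$:
\[
\mathcal R:\ \bigoplus_vT_{z_v}\Sigma\xrightarrow{\ \dot x\ }\RR^{\rE}\xrightarrow{\ \dot\Theta\ }\RR^{\rV},
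\qquad
\mathcal C:\ \bigoplus_f\mathfrak g\to\bigoplus_e\mathfrak g\to\bigoplus_v\mathfrak g .
\]
The first has the standard volumes. The second is the cochain complex of the dual cell decomposition, with coefficients in the local system $\mathfrak g$ of Killing fields. The volume on $\mathfrak g$ is given by the value and the angular velocity of the field at a point. It does not depend on the point, because the isometry group is unimodular.

\begin{lemma}\label{torsion}
The two complexes have the same cohomology, and
\[
\operatorname{tor}\mathcal R=\prod_f\frac{q_f}{2}\ \operatorname{tor}\mathcal C .
\]
In degree one the identification is the derivative of the holonomy.
\end{lemma}

\begin{proof}
For each face choose a linear map $r_f$ which assigns to $\dot x$ displacements of the three corners realising the variations of the three sides. Define $\iota:\mathcal R\to\mathcal C$ as follows.
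\begin{itemize}
\item A displacement $b$ goes to the Killing fields $Y_f$ equal to $r_f(\dot x(b))-b$ at the corners of $f$.
\item A variation $\dot x$ goes to the Killing fields $X_e$ equal to $r_f(\dot x)-r_{f'}(\dot x)$ at both ends of $e$, where $f,f'$ are the adjacent faces.
\item A vector $\dot\Theta$ goes to the rotations about the $z_v$ with angular velocities $\dot\Theta_v$.
\end{itemize}
The oriented sum of the $X_e$ around $v$ vanishes at $z_v$. Its angular velocity is the sum of the variations of the corner angles, as one sees by measuring the angular velocity of $X_e$ along $e$. So $\iota$ is a chain map, with suitable signs. The $X_e$ are the derivatives of the gluing isometries, which gives the statement about holonomy.

In the mapping cone of $\iota$, cancel $\RR^{\rV}$ against the rotations. What remains is
\[
\mathcal K:\ \bigoplus_vT_{z_v}\Sigma\to\RR^{\rE}\oplus\bigoplus_f\mathfrak g\to\bigoplus_e\mathfrak g\to\bigoplus_vT_{z_v}\Sigma .
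\]
Send $(\dot x,Y)$ to the corner displacements $r_f(\dot x)-Y_f$, and $X_e$ to its values at the ends of $e$. This embeds $\mathcal K$ in the sum over $v$ of the complexes
\[
T_{z_v}\Sigma\to\bigoplus_{\text{corners at }v}T_{z_v}\Sigma\to\bigoplus_{\text{edge ends at }v}T_{z_v}\Sigma\to T_{z_v}\Sigma .
\]
These are augmented cochain complexes of cycles, so they are exact with torsion one. The quotient is the identity $\RR^{\rE}\to\RR^{\rE}$. Its first copy records the difference between the variations of $x_e$ seen from the two adjacent faces. Its second copy records the variation of $x_e$ produced by the two end displacements. Hence $\mathcal K$ is exact, and $\iota$ is an isomorphism on cohomology.

It remains to compare volumes. We have $\sn\ell_e\,d\ell_e=c_e^2\,dx_e$. By polar coordinates, the volume on pairs of points is $c_e^2\,dx_e\,dX_e$. By the law of cosines and the formula for the circumradius, the volume on triples is
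\[
\frac{c_1^2c_2^2c_3^2}{\sn\ell_2\,\sn\ell_3\,\sin\alpha_1}\,dx_1dx_2dx_3\,dY_f=\frac{2c_1c_2c_3}{q_f}\,dx_1dx_2dx_3\,dY_f ,
\]
where $\alpha_1$ is the angle opposite side $1$. Each edge borders two faces, so the factors $c_e$ cancel. Thus $\mathcal K$ has torsion one once the volume of $\RR^{\rE}$ is multiplied by $\prod_f2/q_f$. This is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{exact}}

By Lemma~\ref{angle}, the vertex scalings form a subcomplex $\RR^{\rV}\xrightarrow{-H}\RR^{\rV}$ of $\mathcal R$, in degrees $1,2$. Give $\ker H$ its $L^2$ volume and $\operatorname{coker}H$ the dual volume. The torsion of this subcomplex is then $1/\Det H$. The quotient is
\[
\mathcal W:\ \bigoplus_vT_{z_v}\Sigma\longrightarrow\RR^{\rE}/\RR^{\rV},
\]
the derivative of the shears with respect to the positions.

The zero modes enter the long exact sequence as follows. The cokernel of $H$ maps isomorphically to $H^2(\mathcal C)$. The map is $\sum_v\dot\Theta_v$ on the torus, and $\sum_v\dot\Theta_vz_v\in\RR^3$ on the unit sphere. On the torus, $\ker H$ is the direction of dilations in $H^1(\mathcal C)$. On the sphere, it is the quotient of the M\"obius fields by the rotations. These identifications preserve volumes up to fixed constants. Thus $H^0(\mathcal W)$ is the space of conformal vector fields, $H^1(\mathcal W)$ is the tangent space of Teichm\"uller space, and Lemma~\ref{torsion} gives
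\begin{equation}\label{torW}
\frac{\prod dx_e}{\prod du_v}\times d\,\mathrm{Haar}=\mathrm{const}\cdot\Det H\,\prod_f\frac{q_f}2\ \operatorname{tor}\mathcal C\ \prod_vd\hat v(z_v),
\end{equation}
with dilations divided out of $\operatorname{tor}\mathcal C$ on the torus.

The Reidemeister torsion $\operatorname{tor}\mathcal C$ does not depend on the triangulation \cite{Mi}. On the sphere it is therefore a constant. In genus at least two it is a constant multiple of the symplectic volume on $H^1(\Sigma;\mathfrak g)$ \cite{Wi}, hence of the Weil--Petersson volume \cite{Go}. For a torus of area $A$, apply Lemma~\ref{torsion} to a triangulation with one vertex and circumradius $R$. It gives
\[
\operatorname{tor}\mathcal C=4R^2\,dx_1dx_2dx_3=A^{-2}\prod_{i=1}^3c_i\,dc_i=\mathrm{const}\cdot dA\ \frac{d^2\tau}{(\operatorname{Im}\tau)^2}.
\]
So in each case $\operatorname{tor}\mathcal C$ may be replaced by $d\mathfrak m$ in \eqref{torW}.

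Finally we compare normalisations. Consider the integer complex $\mathbb Z^{\rV}\to\mathbb Z^{\rE}\to\mathbb Z^{\rE}\to\mathbb Z^{\rV}$ with maps $u\mapsto u_v+u_w$, $x\mapsto y$ and $y\mapsto\sum_{e\ni v}y_e$. By \cite[\S2]{BL}, the middle map has a kernel of rank $N$, and its nonzero elementary divisors are $1$, except for $2-\chi$ divisors equal to $2$. Since the graph is connected and not bipartite, the cohomology groups have orders $1,2,2^{2-\chi},2$. Taking account of the factor $1/2$ in Lemma~\ref{angle}, the shear measure of Definition~\ref{def:mu} is a constant times $2^N\prod dx_e/\prod du_v$. There are $2N-2\chi$ faces, and the theorem follows. \qed

\medskip

The following crude bound allows us to discard very unlikely events. It is proved in Appendix~\ref{appMoment}.

\begin{lemma}\label{moment}
For $N$ independent points of law $dv_g$, we have $\EE(\log J_N)^2\le CN^C$.
\end{lemma}

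\section{Massive Green's functions on Delaunay triangulations}\label{sFE}

\subsection{Setup}

From now on $g=e^{2\sigma}\hat g$ may have any area $\mathcal V$. We draw $N$ independent points of law $dv_g/\mathcal V$, and put $\lambda=N/\mathcal V$. We measure lengths in the metric $\lambda\hat g$. Its curvature is $\kappa=k/\lambda$, its area element is $dx=\lambda\,d\hat v$, and the points have intensity $t=e^{2\sigma}$. The symbols $\Delta,\nu_j,Q_m,q_f$ now refer to these units. In integrals against $d\hat v$, the gradient of $\sigma$ still refers to $\hat g$.

Let $\mathbb X_\kappa$ be the simply connected surface of curvature $\kappa$. Around a point $x$ we use the chart in which the metric is $|dz|^2/(1+\kappa|z|^2/4)^2$, and we put $B(x,r)=\{|z|<r\}$. Circles are Euclidean circles in this chart, so the Delaunay triangulation has the Euclidean combinatorics.

\begin{Def}
A configuration is \emph{$h$-regular} in $B(x,r)$ if, in this chart and inside this disc, every disc of radius $h$ contains a point, every unit disc contains at most $h$ points, and distinct points are at least $e^{-h}$ apart.
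\end{Def}

Away from the boundary of such a disc, the faces are determined by the points in the disc. They have circumradius $O(h)$ and area at least $e^{-4h}$. In this section $h$ is larger than a fixed constant, and
\begin{equation}\label{regime}
0<m\le1,\qquad L\ge h^2m^{-1/2},\qquad|\kappa|\le L^{-3}.
\end{equation}
We write $A\lesssim B$ for $A\le Ch^CB$, with an absolute exponent. A quantity is \emph{negligible} if it is at most $C(h/m)^Ce^{-ch}$. Replacing $h$ by a fixed multiple in the definition of regularity only changes constants. Constants may depend on $(\Sigma,\hat g)$ and on a bound for $\|\sigma\|_{C^3}$.

The $L^2$ norm is $\|u\|$, and $\|u\|_m^2=\|\nabla u\|^2+m\|u\|^2$. A set as a further subscript restricts the integrals. Let $P_m$ be the orthogonal projection on $S$ for $\|\cdot\|_m$, and put
\[
G=(\Delta+m)^{-1},\qquad G_S=P_mG,\qquad K=G-G_S .
\]
The nonzero eigenvalues of $G_S$ are $(\nu_j^S+m)^{-1}$. Let $I$ be interpolation at the vertices, with values in $S$. Let $\cH u$ be the Hessian of $u$ plus $\kappa u$ times the metric, so that $\ker\cH=\cP$.

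\subsection{Approximation}

\begin{lemma}\label{interp}
In an $h$-regular region the following hold.
\begin{enumerate}
\item[(a)] If $0\le\psi\le1$ and $|\nabla^j\psi|\le C(\sqrt m/h)^j$ for $j=1,2$, then $\|I(\psi u)\|_{m,f}\le C\|u\|_{m,f}$ for $u\in S$ and every face $f$.
\item[(b)] $|u(x)|\lesssim\|u\|_{1,B(x,3h)}$ for $u\in S$.
\item[(c)] There is a locally defined linear map $\tilde I$ with values in $S$ such that $\|u-\tilde Iu\|_{1,B(x,1)}\lesssim\|\cH u\|_{B(x,4h)}$ for all $u\in H^2$.
\end{enumerate}
\end{lemma}

The proof, in Appendix~\ref{appFE}, needs no lower bound on the angles of the triangles.

\begin{lemma}\label{resolvent}
Suppose that a configuration on $\Sigma$ or $\mathbb X_\kappa$ is $h$-regular in $B(x,L)$ for every $x$. Then $0\le K\lesssim1$ and $\|K\delta_x\|\lesssim1$. Moreover $\|e\|\lesssim\|e\|_m$ whenever $P_me=0$.
\end{lemma}

\begin{proof}
Bochner's formula and $|\kappa|\le m$ give $\|\cH Gw\|\le C\|w\|$. Square Lemma~\ref{interp}(c) and integrate over $x$. This gives
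\[
\langle w,Kw\rangle=\|Kw\|_m^2\le\|Gw-\tilde IGw\|_m^2\lesssim\|w\|^2 .
\]
If $P_me=0$, then $\|e\|^2=\langle e,Ke\rangle_m\lesssim\|e\|_m\|e\|$. This is the Aubin--Nitsche argument \cite{Ci}.

For the pointwise bound, put $u=Gw$. By the Bramble--Hilbert lemma there is $p\in\cP$ such that $u-p$ has norm $\lesssim\|w\|$ in $H^2(B(x,3h))$. Write $Kw=(u-p)-(P_mu-p)$. Sobolev's inequality bounds the first term at $x$. The second has norm $\lesssim\|w\|$ in $H^1(B(x,3h))$, so Lemma~\ref{interp}(b) bounds it. Thus $|Kw(x)|\lesssim\|w\|$.
\end{proof}

\subsection{Locality}

Let $S(r)$ be the span of the $\phi_v$ with $z_v\in B(x,r)$. We call $S(L/2)$ the \emph{truncated space} at $x$.

\begin{lemma}\label{local}
Suppose the configuration is $h$-regular in $B(x,L)$.
\begin{enumerate}
\item[(a)] If $u\in S$ is $m$-orthogonal to $S(L/2)$, then $\|u\|_{m,B(x,1)}\le Ce^{-ch}\|u\|_{m,B(x,L/2)}$.
\item[(b)] Let $S'\supset S(L/2)$ be spanned by basis functions, and let $r\le2L/5$. Suppose $u\in S'$ is $m$-orthogonal to every $\phi_v\in S'$ with $z_v\notin B(x,r)$. Then $u$ is within $Ce^{-ch}\|u\|_m$ of its projection on $S(r+L/20)$.
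\end{enumerate}
Part (b) also holds, uniformly in $s\ge0$, for the form $\|u\|_m^2+s\sum_vu(z_v)^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be a radial cutoff falling from $1$ to $0$ across an annulus of width $hm^{-1/2}$. In (a), test $u$ against $I(\psi u)$. By Lemma~\ref{interp}(a), the energy inside the annulus is at most $C$ times the energy of the faces meeting it. So the energy in a disc drops by a factor $C/(C+1)$ when its radius decreases by $7hm^{-1/2}$. There is room for $ch$ such steps.

In (b), test against $u-I(\psi u)$. This gives the same decay for the energy outside a growing disc. For the last cutoff, $I(\psi u)$ lies in $S(r+L/20)$ and is within $Ce^{-ch}\|u\|_m$ of $u$. The diagonal term contributes $s\sum_v(1-\psi(z_v))u(z_v)^2$ to the test, which has the favourable sign.
\end{proof}

We shall apply this to the vertex quantities
\begin{equation}\label{vertex}
[\log Q_1]_{vv},\qquad\frac13\sum_{f\ni v}\log q_f,\qquad\frac13\sum_{f\ni v}\int_fG_S^j(y,y)\,dy\quad(j=1,2,3).
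\end{equation}
Their sums over $v$ are $\log\det Q_1$, $\sum_f\log q_f$ and $\tr G_S^j$. For the first two we take $m=1$.

\begin{lemma}\label{truncate}
Suppose the configuration is $h$-regular in $B(x,L)$. Replace $S$, or any $S'$ as above, by $S(L/2)$, and replace $G$ by the resolvent of $\mathbb X_\kappa$. Then the quantities \eqref{vertex} for $z_v\in B(x,1)$ change by a negligible amount. So does $(A_1A_2A_3)(x,x)$, for any $A_i\in\{G,G_S\}$.
\end{lemma}

\begin{proof}
Lemma~\ref{interp}(b) gives $\|G_S\delta_y\|_m\lesssim m^{-1/2}$, and both resolvents have norm at most $1/m$. Apply $G_S$ to $\delta_y$, or to an $L^2$ function supported near $x$. By Lemma~\ref{local}(b), up to a negligible error the result does not depend on $S'$, and the radius of its support grows by at most $L/10$. The same holds for $G$, by the decay of its kernel at distances large compared with $m^{-1/2}$. Iterating at most three times treats all the products.

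For the logarithm, use
\begin{equation}\label{logQ}
[\log Q_1]_{vv}=\int_0^\infty\Big(\frac1{1+s}-[(Q_1+s)^{-1}]_{vv}\Big)ds .
\end{equation}
By Lemma~\ref{local}(b), truncation changes the integrand by $\lesssim e^{-ch}/(1+s)$. It also changes it by at most $[Q_1]_{vv}/s^2\le e^{Ch}/s^2$, since both resolvent entries lie between $1/(s+[Q_1]_{vv})$ and $1/s$. Split the integral at $s=e^{(C+1)h}$.
\end{proof}

The dependence on the curvature is described by the next lemma, also proved in Appendix~\ref{appFE}.

\begin{lemma}\label{analytic}
Fix an $h$-regular configuration in the disc $|z|<L$. For $|z_v|<1$, the quantities \eqref{vertex} computed with the truncated space extend holomorphically to complex $|\kappa|<L^{-3}$. They are $\lesssim m^{-3}$ there.
\end{lemma}

\section{Local functionals of the sample}\label{sSampling}

\subsection{The gradient expansion}

\begin{Def}
A \emph{score} of range $L$ is a bounded, rotation invariant function $\xi$ of the configuration in $|z|<L$, which may depend on $\kappa$. It is \emph{analytic} if it is bounded and holomorphic for $|\kappa|<L^{-3}$.
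\end{Def}

We write $\xi(x)$ for its value in the chart at $x$. We write $\langle\xi\rangle_{\kappa,t}$ for its mean under the Poisson process of constant intensity $t$ on $\mathbb X_\kappa$. Let $\|\xi\|_*$ be the supremum of its $L^2$ norms under our sample, seen from any $x$, and under these Poisson processes, for $t$ in the range of $e^{2\sigma}$.

\begin{lemma}\label{sampling}
Let $\xi$ be a score of range $L$, with $1\le L\le\lambda^{2/5}$.
\begin{enumerate}
\item[(a)] $|\EE\xi(x)-\langle\xi\rangle_{\kappa,t(x)}|\le C\lambda^{-1}L^4\|\xi\|_*$.
\item[(b)] If $\xi$ is analytic, then $\langle\xi\rangle_{\kappa,t}$ is holomorphic and bounded by $C\sup|\xi|$ for $|\kappa|<L^{-3}$.
\item[(c)] Fix an analytic $\xi$ and put $\Phi(t)=\langle\xi\rangle_{0,t}$. There are smooth functions $A,B$, independent of the surface, such that as $\lambda\to\infty$
\begin{gather*}
\EE\int\xi(x)\,dx=\lambda\int\Phi(t)\,d\hat v+\cL_\xi(\sigma)+o(1),\\
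\cL_\xi(\sigma)=\int\Big(kA(\sigma)+B(\sigma)|\nabla\sigma|^2-\frac{t^2\Phi''(t)}{2\mathcal V}\Big)d\hat v .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
On $B(x,L)$ take as reference the Poisson process of intensity $t(x)$. Let $(\cdot,\cdot)$ and $|\cdot|$ be the scalar product and norm of $L^2(t(x)\,dy)$. The variables $e(w)=e^{-(1,w)}\prod_v(1+w(z_v))$ satisfy $\langle e(w)e(w')\rangle=e^{(w,w')}$. The map sending $U$ to the function $w\mapsto\langle Ue(w)\rangle$ is an isometry from $L^2$ to the Bargmann--Fock space. It sends the multiple Wiener--It\^o integral $I_j(\varphi)$ to $(\varphi,w^{\otimes j})$ \cite{LP}.

Let $U$ be the density of our sample on $B(x,L)$ with respect to the reference. Put $f(y)=t(y)/t(x)-1$. The transform of $U$ is
\[
e^{(f,w)}\Big(1+\frac{(1+f,w)}N\Big)^Ne^{-(1+f,w)} .
\]
Both $|f|$ and $|1+f|/\sqrt N$ are at most $\varepsilon=CL^2/\sqrt\lambda$. If $\varepsilon$ is not small, (a) is trivial, so assume that it is small. Since $|(1+z)e^{-z}|\le e^{|z|^2/2}$, the transform is bounded by $\exp(\varepsilon|w|+\varepsilon^2|w|^2/2)$. It depends on only two linear forms in $w$. By Cauchy's estimate, its part of degree $j$ therefore has norm at most $(C\varepsilon)^j$.

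Let $f_1,f_2$ be the linear and quadratic Taylor terms of $f$ in the chart. Then $|f_1|\le\varepsilon$, $|f_2|\le\varepsilon^2$ and $|f-f_1-f_2|\le\varepsilon^3$. Consequently
\begin{equation}\label{chaos}
U=1+I_1(f_1)+I_1(f_2)+\tfrac12I_2(f_1\otimes f_1)-\tfrac1{2N}I_2(1\otimes1)+O_{L^2}(\varepsilon^3).
\end{equation}
Rotation by $\pi$ shows that $\langle\xi I_1(f_1)\rangle=0$. This proves (a).

For (b), the density of the Poisson process of curvature $\kappa$ with respect to the flat one is $e(w)$, with $w=(1+\kappa|z|^2/4)^{-2}-1$. It is holomorphic in $\kappa$. Its $L^2$ norm is $e^{|w|^2/2}$, and $|w|\le C|\kappa|L^3$.

For (c), we have $\lambda\varepsilon^3\to0$. Pair $\xi$ with the three second order terms of \eqref{chaos} and multiply by $\lambda$. By rotation invariance, the first two converge to smooth functions of $\sigma(x)$ times $\Delta_{\hat g}\sigma$ and $|\nabla\sigma|^2$. The third converges to $-t^2\Phi''(t)/2\mathcal V$, because for constant $s$ the variable $e(s)$ is the density of the process of intensity $(1+s)t$. By (b), $\lambda(\langle\xi\rangle_{\kappa,t}-\Phi(t))$ converges to $kA(\sigma)$. These limits are uniform in $x$. Integrate over $x$, and integrate the term in $\Delta_{\hat g}\sigma$ by parts.
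\end{proof}

We shall use the following case of the two-constants theorem \cite{Ra}. Let $\psi$ be holomorphic in $|\kappa|<r$, with $|\psi|\le b'$ everywhere and $|\psi|\le b\le b'$ on $[2c_0r,r)$. If the absolute constant $c_0$ is small enough, then
\begin{equation}\label{twoconst}
|\psi(\kappa)|+r|\psi'(\kappa)|\le C\,b^{15/16}\,b'^{\,1/16}\qquad\text{for }|\kappa|\le c_0r .
\end{equation}
Indeed, the harmonic measure of the slit, seen from $|\kappa|\le2c_0r$, tends to one as $c_0\to0$.

\subsection{The scores attached to the determinant}

Fix a small $\alpha>0$ and put $m_1=\lambda^{-3/5}$. From now on $h$ is a power of two and $L=h^2m^{-1/2}$. Choose such powers $h_0\asymp m^{-\alpha}$, with a large implied constant, and $h_*\asymp\lambda^\alpha$. For $h\ge h_0$, negligible quantities are $O(e^{-ch})$. For $m_1\le m\le1$ and $h\le h_*$ we have $L^3=o(\lambda)$, so \eqref{regime} holds.

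For our sample and for the Poisson processes, a union bound shows that $h$-regularity in a disc of radius $r$ fails with probability at most $Cr^2e^{-ch}$. Let $\cG$ be the event that the configuration is $h_*$-regular in $B(x,\lambda^{2/5})$ for every $x$. Then $\mathbb P(\cG^c)\le Ce^{-ch_*}$.

For any of the quantities $a_v$ in \eqref{vertex}, define
\[
\xi^h(x)=\mathbf 1\{h\text{-regular in }B(x,L)\}\ \frac1{|B(x,1)|}\sum_{z_v\in B(x,1)}a_v ,
\]
where $a_v$ is computed with the truncated space at $x$. By Lemma~\ref{analytic}, this is an analytic score and is $\lesssim m^{-3}$. By Lemma~\ref{truncate},
\begin{equation}\label{represent}
\sum_va_v=\int\xi^{h_*}(x)\,dx+O(e^{-ch_*})\qquad\text{on }\cG .
\end{equation}
The same lemma shows that for $h\ge h_0$ the increment $\xi'=\xi^{2h}-\xi^h$ satisfies $\|\xi'\|_*\le Ce^{-ch}$. The Poisson part of this bound holds at every real curvature in the disc of analyticity. Lemma~\ref{sampling}(a,b) and \eqref{twoconst} then give, for $h_0\le h<h_*$,
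\begin{equation}\label{increment}
|\EE\xi'(x)-\langle\xi'\rangle_{\kappa,t(x)}|+|\langle\xi'\rangle_{\kappa,t}-\langle\xi'\rangle_{0,t}|\le C\lambda^{-1}e^{-ch}.
\end{equation}

\section{A uniform estimate at intermediate scales}\label{sUniform}

\subsection{The statement}

The discretisation error at the length scale $m^{-1/2}$ is measured by
\[
T(m)=\tr G^3-\tr G_S^3 .
\]
For rescalings of a fixed closed surface with $m\,\Area\ge1$, the heat trace expansion gives
\begin{equation}\label{gamma}
\frac{\tr G^3}{\Area}=\gamma_m(\kappa)+O(\Area^{-2}m^{-4}),\qquad\gamma_m(\kappa)=\frac1{8\pi m^2}+\frac\kappa{12\pi m^3}.
\end{equation}
Let $\xi^h_m$ be the score attached to $\tr G_S^3$, and put
\[
p_m(t)=\gamma_m(0)-\lim_{h\to\infty}\langle\xi_m^h\rangle_{0,t}.
\]

\begin{Prop}\label{uniform}
If $\alpha$ is small enough, then $|p_m(t)|\le Cm^{-5/4}$ for $0<m\le1$, and
\[
\Big|\EE[T(m);\cG]-\lambda\int p_m(t)\,d\hat v\Big|\le Cm^{-11/4}\qquad\text{for }m_1\le m\le1 .
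\]
\end{Prop}

What matters is that $11/4<3$, since $T(m)$ will be integrated against $m^2dm$. The error per unit area is of size $m^{-1}$ and has range about $m^{-1/2}$. A direct use of Lemma~\ref{sampling}(a) would thus give only $m^{-3}$, and would leave the coefficient of $\log N$ undetermined. The gain comes from showing that the leading part of the error has a shorter range.

\subsection{The dependence on the curvature}

Take $h=h_0$, and let $\psi(\kappa')=\gamma_m(\kappa')-\langle\xi_m^h\rangle_{\kappa',t}$. This function is holomorphic and $\lesssim m^{-3}$ in $|\kappa'|<L^{-3}$.

For real $\kappa'\in[2c_0L^{-3},L^{-3})$, consider the homogeneous Poisson process on the sphere $\mathbb X_{\kappa'}$. Its area is $O(L^3)$, so the process is $h$-regular everywhere except with negligible probability. On this event, comparison of eigenvalues and Lemma~\ref{resolvent} give
\[
0\le T(m)\le3\|K\|\tr G^2\lesssim\Area/m .
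\]
By Lemma~\ref{truncate} and \eqref{gamma}, it follows that $|\psi(\kappa')|\lesssim m^{-1}$. Now \eqref{twoconst} gives $|\psi(0)|\lesssim m^{-9/8}$ and $|\psi'|\lesssim m^{-21/8}$ on $|\kappa'|\le c_0L^{-3}$.

Add the increments, using \eqref{increment}. For small $\alpha$ we obtain the bound on $p_m$, and for $\kappa=k/\lambda$ and $m\ge m_1$,
\begin{equation}\label{step1}
\big|\gamma_m(\kappa)-\langle\xi_m^{h_*}\rangle_{\kappa,t}-p_m(t)\big|\le C\lambda^{-1}m^{-11/4}.
\end{equation}

\subsection{The dependence on the density}

By cyclicity of the trace,
\[
T(m)=\int\rho(x)\,dx,\qquad\rho(x)=(3GKG-3GK^2+K^3)(x,x).
\]
Let $\rho^h(x)$ be the same expression, computed with the truncated space and the resolvent of $\mathbb X_\kappa$, times the indicator of $h$-regularity in $B(x,L)$. It is a score bounded by $C(h/m)^C$. By Lemma~\ref{truncate}, $T(m)=\int\rho^{h_*}dx+O(e^{-ch_*})$ on $\cG$, and the increments of $\rho^h$ satisfy the first half of \eqref{increment}. We next decompose $\rho^h$ for $h=h_0$.

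Put $m'=\sqrt m$ and $L'=h^2m'^{-1/2}$. Let $u_x=G^2\delta_x$, computed in $\mathbb X_\kappa$. Let $P^y$ be the $m'$-orthogonal projection on the span of the $\phi_v$ with $z_v\in B(y,L'/2)$. For $y\in B(x,L)$ define
\[
\zeta(x,y)=\mathbf 1\{h\text{-regular in }B(y,L')\}\ \frac{\|u_x-P^yu_x\|^2_{m',B(y,1)}}{|B(y,1)|},
\]
and put $\zeta(x,y)=0$ otherwise. Then
\[
\rho_1(y)=3\int\zeta(x,y)\,dx,\qquad\rho_2(x)=\rho^h(x)-3\int\zeta(x,y)\,dy
\]
are scores of ranges $L'$ and $3L$, and $\int\rho^h=\int\rho_1+\int\rho_2$.

\begin{lemma}\label{split}
We have $\|\rho_1\|_*\lesssim m^{-3/2}$ and $\|\rho_2\|_*\lesssim m^{-1/2}$.
\end{lemma}

\begin{proof}
Note that $\|\cH u_x\|^2\le C\|G\delta_x\|^2\le C/m$.

For $\rho_1$, write $u_x=\tilde Iu_x+w$ near $y$. By Lemma~\ref{local}(a) with $m'$ and $L'$, the function $(1-P^y)\tilde Iu_x$ is negligible on $B(y,1)$. By Lemma~\ref{interp}(c),
\[
\|(1-P^y)w\|_{m',B(y,1)}\le2\|w\|_{m',B(y,2L'/3)}\lesssim\|\cH u_x\|_{B(y,L')} .
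\]
The function $|\cH u_x|$ depends only on the distance to $x$. Squaring and integrating over $x$ therefore gives $\rho_1\lesssim L'^2/m\lesssim m^{-3/2}$.

For $\rho_2$, we may assume $h$-regularity in $B(x,3L)$ and in $B(y,L')$ for all $y\in B(x,L)$, since the complementary event contributes a negligible amount. Extend the configuration in $B(x,3L)$ to a $Ch$-regular configuration on all of $\mathbb X_\kappa$, by adding a generic net outside the disc. By Lemma~\ref{truncate}, $\rho^h(x)$ differs negligibly from $\rho(x)$ for this extension. Lemma~\ref{resolvent} gives
\[
|GK^2(x,x)|\le\|G\delta_x\|\,\|K\|\,\|K\delta_x\|\lesssim m^{-1/2},\qquad K^3(x,x)\lesssim1 .
\]
Put $e=(1-P_m)u_x$. Then $GKG(x,x)=\|e\|_m^2\lesssim m^{-1}$. Since projections minimise the distance to $S$,
\[
\|e\|_m^2\le\|(1-P_{m'})u_x\|^2_{m'}\le\|e\|_m^2+m'\|e\|^2 .
\]
By Lemma~\ref{resolvent}, the last term is $\lesssim m'\|e\|_m^2\lesssim m^{-1/2}$.

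It remains to see that $\|(1-P_{m'})u_x\|_{m'}^2$ differs negligibly from $\int\zeta(x,y)\,dy$. The function $u_x$ is negligible outside $B(x,L/10)$. By Lemma~\ref{local}(b), $P_{m'}u_x$ is then negligible outside $B(x,L/5)$. For $y\in B(x,L)$, the function $P_{m'}u_x-P^yu_x\in S$ is $m'$-orthogonal to the range of $P^y$. So it is negligible on $B(y,1)$, by Lemma~\ref{local}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
By Lemma~\ref{split}, both $L'^4\|\rho_1\|_*$ and $L^4\|\rho_2\|_*$ are $\lesssim m^{-5/2}$. Apply Lemma~\ref{sampling}(a) to $\rho_1$, $\rho_2$ and the increments, and integrate over $\Sigma$, whose area is of order $\lambda$. For small $\alpha$ this gives
\[
\EE[T(m);\cG]=\lambda\int\Psi(t)\,d\hat v+O(m^{-11/4}),\qquad\Psi(t)=\langle\rho_1+\rho_2+\rho^{h_*}-\rho^{h_0}\rangle_{\kappa,t}.
\]
To identify $\Psi$, put a Poisson process of constant intensity $t$ on $\Sigma$. Compute the mean of $T(m)\mathbf 1_\cG$ in two ways, once with $\rho^{h_*}$ and once with \eqref{represent}. By \eqref{gamma},
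\[
\Psi(t)=\gamma_m(\kappa)-\langle\xi_m^{h_*}\rangle_{\kappa,t}+O(\lambda^{-2}m^{-4}).
\]
Since $\lambda^{-1}m^{-4}\le m^{-7/3}$ for $m\ge m_1$, the proposition follows from \eqref{step1}.
\end{proof}

\section{The scaling limit}\label{sLimit}

\subsection{Comparison with the continuous determinant}

Put $m_0=-2\kappa$, and
\[
W(m)=\log|\det Q_m|-\log|{\det}_\zeta(\Delta+m)| .
\]
The two determinants have the same zero modes at $m_0$, by Section~\ref{ssH}. So on $\cG$ the function $W$ extends continuously to $m_0$.

The constant term of the heat trace of $\Delta_{\hat g}+s$ is $\chi/6-s\,\hat v(\Sigma)/4\pi$. At $s=-2k$ it equals $7\chi/6$, by Gauss--Bonnet. The scaling rule for zeta determinants therefore gives
\[
W(m_0)=\log\Det H-\log Z_0(\hat g)+\tfrac76\chi\log\lambda .
\]
Returning to the units of $\hat g$ multiplies each of the $2N-2\chi$ numbers $q_f$ by $\sqrt\lambda$. Let $\hat J_N$ be the density of $\mu_N$ with respect to $d\mathfrak m\prod d\hat v$. On $\cG$, Theorem~\ref{exact} becomes
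\begin{equation}\label{Jhat}
\log\hat J_N=\log C_\chi-N\log2+\Big(N-\frac{13}6\chi\Big)\log\lambda+\log Z_0(\hat g)+X,
\end{equation}
where $X=W(m_0)+\sum_f\log q_f$.

\begin{lemma}\label{taylor}
There are absolute constants $c_1,c_2$ such that, uniformly on $\cG$,
\begin{align*}
X={}&\log\det Q_1+\sum_f\log q_f-(1+2\kappa)\tr G_S-\tfrac12(1+2\kappa)^2\tr G_S^2\\
&+(c_1+c_2\kappa)\Area+\int_{m_1}^1(m+2\kappa)^2\,T(m)\,dm+o(1).
\end{align*}
In the first line $G_S$ is taken at $m=1$.
\end{lemma}

\begin{proof}
Let $\mathcal T_m$ be the second order Taylor polynomial of $W$ at $m$, evaluated at $m_0$. Since $W'''=-2T$,
\[
\mathcal T_{m_1}=\mathcal T_1+\int_{m_1}^1(m-m_0)^2\,T(m)\,dm .
\]
Near $m=1$ the heat expansion gives, together with two derivatives,
\[
\log{\det}_\zeta(\Delta+m)=\frac{\Area}{4\pi}\,m(1-\log m)+\frac\chi6\log m+O(\lambda^{-1}).
\]
As $2\pi\chi=\kappa\,\Area$, the term $\mathcal T_1$ has the stated form. We must show that $W(m_0)-\mathcal T_{m_1}\to0$.

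Put $w_j=(m_1-m_0)/(\nu_j+m_1)$. Define $w_j^S$ in the same way, with $w_j^S=0$ for $j\ge N$. The Hadamard product for the determinant gives
\[
W(m_0)-\mathcal T_{m_1}={\sum_j}'\big(\ell(w_j^S)-\ell(w_j)\big),\qquad\ell(w)=\log|1-w|+w+\tfrac12w^2,
\]
where the prime omits the common zero modes. Lemma~\ref{resolvent} with $h=h_*$ gives $0\le w_j-w_j^S\lesssim m_1$.

We have $|\ell'(w)|=w^2/|1-w|$. On $[w_j^S,w_j]$ this is at most twice its value at $w_j$. For $w_j<1$ this follows from monotonicity. The only other case is $j=0$ on the sphere, where $w_0-1=2/(\lambda m_1)$ is much larger than $h_*^Cm_1$. Finally, Weyl's law gives $|\nu_j+m_0|\ge c(1+j)/\lambda$ for all retained $j$. Hence
\[
|W(m_0)-\mathcal T_{m_1}|\lesssim{\sum_j}'\frac{m_1^3}{(\nu_j+m_1)|\nu_j+m_0|}\le C\lambda m_1^2\log\lambda=C\lambda^{-1/5}\log\lambda .
\]
For small $\alpha$, the hidden power of $h_*$ does not prevent convergence to zero.
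\end{proof}

\subsection{Existence of the expansion}

Let $n$ be a large power of two. We truncate the formula of Lemma~\ref{taylor} to obtain a single analytic score $\Xi_n$. Replace the four terms of the first line by their scores at level $h=n$, keep the constant $c_1+c_2\kappa$, and replace the integral by
\[
\int_{1/n}^1(m+2\kappa)^2\big(\gamma_m(\kappa)-\xi_m^n\big)\,dm .
\]
Let $\Phi_n,A_n,B_n,\cL_n$ be the objects attached to $\Xi_n$ by Lemma~\ref{sampling}(c). The bounds on the increments and on $p_m$ show that $\Phi_n$ converges locally uniformly to a function $\Phi$.

We compare the mean of each omitted part with its contribution to $\lambda\int(\Phi-\Phi_n)(t)\,d\hat v$.
\begin{itemize}
\item The levels $h\ge n$ give an error $O(e^{-cn})$, by \eqref{represent} and \eqref{increment}.
\item The masses $m_1\le m\le1/n$ give an error at most $C\int_0^{1/n}(m^2m^{-11/4}+m\,m^{-5/4})\,dm$, by Proposition~\ref{uniform}. The second term accounts for replacing $(m+2\kappa)^2$ by $m^2$.
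\item The masses $m<m_1$ occur only in $\Phi$. They give $O(\lambda m_1^{7/4})=O(\lambda^{-1/20})$.
\end{itemize}
Consequently
\[
\limsup_{N\to\infty}\Big|\EE[X;\cG]-\lambda\int\Phi(t)\,d\hat v-\cL_n(\sigma)\Big|\le Cn^{-1/4}.
\]
It follows that $\cL_n$ converges to a functional $\cL$, uniformly on $C^3$-bounded sets of $\sigma$. Lemma~\ref{moment} allows us to remove the event $\cG$ from \eqref{Jhat}. We obtain
\begin{equation}\label{expansion}
\begin{split}
\EE\log\hat J_N={}&\log C_\chi-N\log2+\Big(N-\frac{13}6\chi\Big)\log\lambda+\log Z_0(\hat g)\\
&+\lambda\int\Phi(t)\,d\hat v+\cL(\sigma)+o(1).
\end{split}
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\subsubsection{Scaling}

Adding a constant $s$ to $\sigma$ does not change the law of the $N$ points, and it replaces $\lambda$ by $e^{-2s}\lambda$. So the left side of \eqref{expansion} is unchanged. At order $N$, with $\sigma$ constant, this gives
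\[
\Phi(t)=t\log t+a't
\]
for an absolute constant $a'$. The sum $N\log\lambda+\lambda\int\Phi(t)\,d\hat v$ is then exactly invariant, for every $\sigma$. At order one we therefore get
\begin{equation}\label{shift}
\cL(\sigma+s)=\cL(\sigma)-\tfrac{13}3\chi s .
\end{equation}

For constant $\sigma$ on a flat torus, $\cL_n=-t\Phi_n''(t)/2$. So $\Phi_n''$ converges locally uniformly, necessarily to $\Phi''=1/t$. On any surface, the last term of $\cL_n$ thus tends to $-1/2$. For constant $\sigma$ on the sphere, \eqref{shift} now shows that
\[
A_n(s)\longrightarrow A_\infty-\frac{13}{6\pi}s
\]
locally uniformly, for some constant $A_\infty$. Hence on any surface
\begin{equation}\label{Lform}
\cL(\sigma)=2\pi\chi A_\infty-\frac12-\frac{13}{6\pi}\int k\sigma\,d\hat v+\mathcal B(\sigma),
\end{equation}
where $\mathcal B$ is the limit of $\mathcal B_n(\sigma)=\int B_n(\sigma)|\nabla\sigma|^2d\hat v$. This limit is uniform on $C^3$-bounded sets. By \eqref{shift} and Gauss--Bonnet, $\mathcal B(\sigma+s)=\mathcal B(\sigma)$.

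Let $\pi_\sigma$ be the image of the measure $|\nabla\sigma|^2d\hat v$ under $\sigma$. It has compact support in $\RR$. For two functions $\sigma,\sigma'$, possibly on different surfaces, the quantity
\[
\int\mathcal B_n(\sigma+s')\,d\pi_{\sigma'}(s')=\iint B_n(s+s')\,d\pi_\sigma(s)\,d\pi_{\sigma'}(s')
\]
is symmetric in $\sigma,\sigma'$. In the limit, $\mathcal B(\sigma)\,\pi_{\sigma'}(\RR)=\mathcal B(\sigma')\,\pi_\sigma(\RR)$. Therefore
\[
\mathcal B(\sigma)=B_\infty\int|\nabla\sigma|^2d\hat v ,
\]
with the same constant $B_\infty$ for all surfaces.

Now let $g$ have unit area. Then $\lambda=N$ and $\mathcal F_N(g)=\EE\log\hat J_N-N\int t\log t\,d\hat v$. With $a=a'-\log2$, equations \eqref{expansion} and \eqref{Lform} give
\begin{equation}\label{almost}
\begin{split}
\mathcal F_N(g)={}&N\log N+aN-\frac{13}6\chi\log N+b_\chi+\log Z_0(\hat g)\\
&+\int\Big(B_\infty|\nabla\sigma|^2-\frac{13}{6\pi}k\sigma\Big)d\hat v+o(1).
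\end{split}
\end{equation}

\subsubsection{M\"obius invariance}

On the sphere, $\mu_N$ is M\"obius invariant. So $\mathcal F_N$ takes the same value on the unit area round metric $\hat g/4\pi$ and on its pullback $e^{2\psi}\hat g/4\pi$ by a M\"obius transformation. Choose one which is not a rotation, so that $\int|\nabla\psi|^2d\hat v>0$.

Among metrics of fixed area, the Liouville action is stationary at those of constant curvature. It is therefore constant along the M\"obius orbit, and
\[
\int\big(|\nabla\psi|^2+2\psi\big)\,d\hat v=0 .
\]
Comparing \eqref{almost} for the two metrics gives $(B_\infty+\frac{13}{12\pi})\int|\nabla\psi|^2d\hat v=0$. Hence $B_\infty=-26/24\pi$, and the integral in \eqref{almost} equals $-\frac{26}{24\pi}S_L(\sigma)$ on every surface. This proves Theorem~\ref{main}. \qed

\subsection{Proof of the corollaries}

For $g$ of unit area, Polyakov's formula \cite{Po,OPS} reads
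\[
\log{\det}'_\zeta\Delta_g=\log\frac{{\det}'_\zeta\Delta_{\hat g}}{\hat v(\Sigma)}-\frac1{12\pi}S_L(\sigma).
\]
The limit in Corollary~\ref{critical} thus depends on $\sigma$ through $\exp(\frac{d-26}{24\pi}S_L(\sigma))$. For $k=-1$, the determinant ${\det}'_\zeta\Delta_{\hat g}$ is a constant times $Z'_{\mathrm{Sel}}(1)$ \cite{Sa}. This proves Corollary~\ref{critical}.

On the sphere, the same formula gives $\log\Zgh(g)=13\log{\det}'_\zeta\Delta_g+\mathrm{const}$. The metrics $g_{\underline\epsilon}$ share one area form. Their Dirichlet forms are $4\int|\bar\partial u-\beta\partial u|^2(1-|\beta|^2)^{-1}d^2z$. These have no mixed term in $\epsilon_1,\epsilon_2$, and their first variations $\dot\Delta_i$ are the forms $-8\operatorname{Re}\int\beta_i(\partial u)^2d^2z$.

Because the supports are disjoint, Duhamel's formula shows that the mixed derivative of the heat trace vanishes to all orders at time zero. So the mixed derivative of $\log{\det}'_\zeta\Delta$ needs no regularisation. It equals $-\tr(\dot\Delta_1\Gamma\dot\Delta_2\Gamma)$, where $\Gamma$ is the Green's function. Off the diagonal, $\partial_{x_1}\partial_{x_2}\Gamma=-1/(4\pi(x_1-x_2)^2)$ and $\partial_{x_1}\bar\partial_{x_2}\Gamma=0$. The mixed derivative is therefore
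\[
-\frac2{\pi^2}\operatorname{Re}\iint\frac{\beta_1(x_1)\beta_2(x_2)}{(x_1-x_2)^4}\,d^2x_1\,d^2x_2 .
\]
Multiplying by $13$ proves Corollary~\ref{ope}. \qed

\section{Discussion and perspectives}\label{sDiscussion}

\subsection{The values $-2$ and $-26$}

The coefficient $13\chi/6$ in \eqref{Jhat} has three sources. The Laplacian contributes $\chi/6$. The mass term $-2k$ in $H$ contributes $\chi$. The circumradii contribute another $\chi$, through Euler's formula. In units of central charge this is $26=2+12+12$.

Corollary~\ref{ope} is consistent with the scaling limit found in \cite{DS}. There $\beta_i=\bar\partial F_i$, and the displacements $F_i$ themselves have disjoint compact supports. The kernel $(x_1-x_2)^{-4}$ is then holomorphic on the support of $F_1$. So the double integral vanishes by Stokes' formula, whatever the value of $c$. In Corollary~\ref{ope} only the $\beta_i$ have disjoint supports. The displacements are in general nonzero in the region between them, and the integral does determine $c$.

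\subsection{Relations with other work}

Zeta determinants of scalar Laplacians have been obtained from lattice determinants on flat domains and flat cone surfaces built from periodic lattices; see \cite{Ke,Gr,IK}. For Regge surfaces, Menotti and Peirano \cite{MP} computed the continuous ghost determinant of the cone metric, and Menotti \cite{Me} used M\"obius invariance to constrain the form of the resulting action. Catterall and Mottola \cite{CM} gave numerical evidence for the ghost anomaly in dynamical triangulations. We know of no earlier derivation of \eqref{Zgh} from a finite-dimensional measure on triangulations.

Several ingredients have precedents. The operator $H$ belongs to the theory of discrete conformal maps \cite{BPS}, and is studied in \cite{IL}. Lemma~\ref{torsion} is a two-dimensional analogue of known relations between edge-length measures, vertex positions and torsion in three-dimensional gravity \cite{BF,BN}. Leibon \cite{Le} computed the curvature correction to the number of faces of a random Delaunay triangulation. The use of scores of growing range follows the method of stabilisation \cite{PY}.

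Theorem~\ref{main} evaluates the density of the model on configurations which approximate a smooth metric. It makes no statement about typical samples of $\mu_N$. Scaling limits of typical random surfaces, such as those in \cite{BC,HY}, are a separate question.

\subsection{Open questions and possible extensions}

\noindent\textbf{1:} The matter in Corollary~\ref{critical} is continuous. Does the conformal Laplacian of \cite{DS} satisfy the analogue of Theorem~\ref{main}, with $c=-2$? This would give the critical dimension in a fully discrete model. Our estimates use the finite element structure of $H$ and do not apply to that operator.

\medskip
\noindent\textbf{2:} Does the same limit arise for other isotropic sampling procedures with short-range dependence?

\medskip
\noindent\textbf{3:} Can the result be extended to surfaces with boundary or with conical singularities?

\appendix

\section{Proofs of Lemmas~\ref{interp} and \ref{analytic}}\label{appFE}

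\subsection{Interpolation on one triangle}

Let $e$ vanish at the vertices of a Euclidean triangle with circumradius $R$ and longest side $\ell$. By Rolle's theorem, its derivative in the direction of any side is at most $\ell\sup|D^2e|$ on the whole triangle. The two shorter sides meet at an angle whose sine is $\ell/2R$. Hence
\begin{equation}\label{circum}
\sup|\nabla e|\le4R\sup|D^2e| .
\end{equation}
This is a form of \cite[Lemma~1]{DS}.

In curvature $\kappa$ we use the central projection $w=z/(1-\kappa|z|^2/4)$. In this chart geodesics are straight, and the metric is
\begin{equation}\label{gnomonic}
\frac{|dw|^2}{1+\kappa|w|^2}-\frac{\kappa\,(w\cdot dw)^2}{(1+\kappa|w|^2)^2}.
\end{equation}
Put $\omega=(1+\kappa|w|^2)^{-1/2}$. Then $\cH(\omega\tilde u)=\omega D^2\tilde u$, so $\cP$ consists of the affine functions multiplied by $\omega$. In particular the Bramble--Hilbert lemma holds on discs of radius $O(h)$, with $\cP$ and $\cH$ in place of the affine functions and the Hessian.

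Centre the chart at the circumcentre of a face $f$. Then \eqref{circum} gives
\begin{equation}\label{onetri}
\sup_f\big(|\nabla(u-Iu)|+h^{-1}|u-Iu|\big)\le Ch\sup_f|\cH u| .
\end{equation}
For $u\in\cP$, affine invariance and $|\kappa|h\le\sqrt m$ give
\begin{equation}\label{inverse}
|f|^{1/2}\sup_f|u|\le C\|u\|_f,\qquad|f|^{1/2}\sup_f|\nabla u|\le C\|u\|_{m,f}.
\end{equation}

\subsection{Proof of Lemma~\ref{interp}}

(a) We have $\sup_f|I(\psi u)|\le C\sup_f|u|$, so \eqref{inverse} controls the $L^2$ norm. For the gradient, apply \eqref{onetri} to $\psi u$. Then use $|\cH(\psi u)|\le2|\nabla\psi||\nabla u|+|u||\nabla^2\psi|$ and \eqref{inverse}.

(b) Faces have area at least $e^{-4h}$. So by \eqref{inverse}, $|\nabla u|\le Ce^{2h}\|u\|_{1,B(x,3h)}$ on $B(x,1)$. We also have
\[
|u(x)|\le C\|u\|_{B(x,1)}+C\int_{|z|<1}\frac{|\nabla u|}{|z|}\,d^2z .
\]
Use the pointwise bound on $|z|<e^{-2h}$, and the Cauchy--Schwarz inequality on the rest. This gives the claim, with a factor $C\sqrt h$.

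(c) Let $\mathcal A$ be averaging against a smooth positive radial kernel of radius one. Elements of $\cP$ are eigenfunctions of $\Delta$ with a common eigenvalue, so $\mathcal A$ acts on $\cP$ as a scalar. Normalise this scalar to one, and put $\tilde I=I\mathcal A$. By \eqref{onetri}, $\|\tilde Iu\|_{1,B(x,1)}\lesssim\|u\|_{B(x,4h)}$. Since $\tilde I$ is the identity on $\cP$, the Bramble--Hilbert lemma gives the claim. \qed

\subsection{Proof of Lemma~\ref{analytic}}

A circle with Euclidean centre $o$ and radius $R$ has geodesic curvature $(1+\kappa(|o|^2-R^2)/4)/R$. This settles the claim for $\log q_f$.

Let $Y_\kappa$ be the piecewise affine interpolant of $z\mapsto z/(1-\kappa|z|^2/4)$ on the Euclidean Delaunay triangulation. For real $\kappa$ it maps each Euclidean triangle onto the corresponding geodesic triangle in the chart $w$. Its two components are holomorphic in $\kappa$. By \eqref{circum}, $DY_\kappa=1+O(|\kappa|L^2)$, also for complex $\kappa$.

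Pull back by $Y_\kappa$. An element of $S$ becomes $\omega\circ Y_\kappa$ times a piecewise affine function on the fixed Euclidean triangulation. The factor $\omega\circ Y_\kappa$ and the pullback of \eqref{gnomonic} are holomorphic, and differ from their flat values by $O(|\kappa|L^2)$. The gradient of the factor is $O(|\kappa|L)=O(|\kappa|L^2\sqrt m)$. Passing to the basis $\phi_v$ multiplies the value at each vertex by $1/\omega(Y_\kappa(z_v))$. By Lemma~\ref{interp}(a), this operation is within $O(|\kappa|L^2)$ of the identity, both in $L^2$ and in $\|\cdot\|_m$. Thus, on the truncated space,
\[
Q_m(\kappa)=Q_m(0)^{1/2}(1+E_\kappa)\,Q_m(0)^{1/2},\qquad\|E_\kappa\|\le C|\kappa|L^2\le\tfrac12,
\]
with $E_\kappa$ holomorphic. Likewise $M(\kappa)$, and the mass matrix $M_v(\kappa)$ of the faces at $v$, are holomorphic and bounded as forms by $CM(0)\le Cm^{-1}Q_m(0)$.

The last quantity in \eqref{vertex} is $\frac13\tr\big(M_vQ_m^{-1}(MQ_m^{-1})^{j-1}\big)$. It is therefore holomorphic. It is $\lesssim m^{-j}$, because $M_v$ has rank $O(h^3)$.

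Finally, write $Q=Q_1(0)$. Its spectrum lies in $[e^{-Ch},e^{Ch}]$, so $|[\log Q]_{vv}|\le Ch$. By the resolvent identity, passing from $0$ to $\kappa$ changes the integrand of \eqref{logQ} by at most $C[Q(Q+s)^{-2}]_{vv}$. The integral of $[Q(Q+s)^{-2}]_{vv}$ over $s>0$ is one. \qed

\section{Proof of Lemma~\ref{moment}}\label{appMoment}

Here we use the units of $\hat g$. Suppose first that $k\le0$, and let $\ell$ be the length of the shortest edge. The circumradii are bounded by the diameter of $\Sigma$. So all faces have area at least $c\ell^3$, and $c\le q_f\le C/\ell$. The spectrum of $M$ lies in $[c\ell^3,C]$. The nonzero numbers $\nu_j^S-2k$ lie in $[c,CN\ell^{-6}]$. By Theorem~\ref{exact},
\[
|\log J_N|\le CN(\log N+|\log\ell|),
\]
and $\EE(\log\ell)^2\le CN^2$.

On the sphere we use \eqref{DEmeasure}, with stereographic projection from $z_1$. Relabel the points so that $z_2z_3$ is an edge. By \cite{DE}, $\mathcal D$ is the matrix of the form $\sum_f4A_fR_f^{-2}|\nabla\varphi(f)|^2$. The sum is over the finite faces, $A_f$ and $R_f$ are their Euclidean areas and circumradii, and $\nabla\varphi(f)$ is the derivative $\partial$ of the affine interpolant.

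Order the remaining vertices so that each forms a face with two earlier ones. In the Cauchy--Binet formula, these faces give a triangular minor. Hence ${\det}'\mathcal D\ge\prod\ell_f^2/(4A_fR_f^2)$, where the product is over these faces and $\ell_f$ is the side opposite the new vertex. Hadamard's inequality bounds ${\det}'\mathcal D$ from above by the product of its diagonal entries.

Thus $|\log J_N|\le CN(\log N+Y)$. Here $Y$ is the largest absolute value among the logarithms of the distances between two finite points, of the areas spanned by three, and of the numbers $1+|z_v|$. There are $O(N^3)$ such logarithms, and each has a bounded second moment. \qed

\begin{thebibliography}{OPS}

\bibitem[BF]{BF} A. Baratin and L. Freidel, \emph{Hidden quantum gravity in 3D Feynman diagrams}, Class. Quantum Grav. 24 (2007).

\bibitem[BN]{BN} J. Barrett and I. Naish-Guzman, \emph{The Ponzano--Regge model}, Class. Quantum Grav. 26 (2009).

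\bibitem[BPS]{BPS} A. Bobenko, U. Pinkall and B. Springborn, \emph{Discrete conformal maps and ideal hyperbolic polyhedra}, Geom. Topol. 19 (2015).

\bibitem[BL]{BL} F. Bonahon and X. Liu, \emph{Representations of the quantum Teichm\"uller space and invariants of surface diffeomorphisms}, Geom. Topol. 11 (2007).

\bibitem[BC]{BC} T. Budd and N. Curien, \emph{Random punctured hyperbolic surfaces \& the Brownian sphere}, arXiv:2508.18792.

\bibitem[CM]{CM} S. Catterall and E. Mottola, \emph{Reconstructing the conformal mode in simplicial gravity}, arXiv:hep-lat/9909074.

\bibitem[CDE]{CDE} S. Charbonnier, F. David and B. Eynard, \emph{Local properties of the random Delaunay triangulation model and topological models of 2D gravity}, Ann. Inst. Henri Poincar\'e D 6 (2019).

\bibitem[CFL]{CFL} N. Christ, R. Friedberg and T. D. Lee, \emph{Random lattice field theory: general formulation}, Nucl. Phys. B 202 (1982).

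\bibitem[Ci]{Ci} P. Ciarlet, \emph{The Finite Element Method for Elliptic Problems}, North-Holland, 1978.

\bibitem[DE]{DE} F. David and B. Eynard, \emph{Planar maps, circle patterns and 2D gravity}, Ann. Inst. Henri Poincar\'e D 1 (2014).

\bibitem[DS]{DS} F. David and J. Scott, \emph{Perturbing isoradial triangulations}, arXiv:2111.13560.

\bibitem[DP]{DP} E. D'Hoker and D. H. Phong, \emph{Multiloop amplitudes for the bosonic Polyakov string}, Nucl. Phys. B 269 (1986).

\bibitem[Go]{Go} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gr]{Gr} R. L. Greenblatt, \emph{Discrete and zeta-regularized determinants of the Laplacian on polygonal domains with Dirichlet boundary conditions}, arXiv:2102.04837.

\bibitem[GRV]{GRV} C. Guillarmou, R. Rhodes and V. Vargas, \emph{Polyakov's formulation of 2d bosonic string theory}, Publ. Math. IH\'ES 130 (2019).

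\bibitem[HY]{HY} N. Holden and P. Yu, \emph{The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity}, arXiv:2610.10505.

\bibitem[IL]{IL} I. Izmestiev and W. Y. Lam, \emph{Discrete Laplacians -- spherical and hyperbolic}, arXiv:2408.04877.

\bibitem[IK]{IK} K. Izyurov and M. Khristoforov, \emph{Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces}, arXiv:2007.08941.

\bibitem[Ke]{Ke} R. Kenyon, \emph{The asymptotic determinant of the discrete Laplacian}, Acta Math. 185 (2000).

\bibitem[LP]{LP} G. Last and M. Penrose, \emph{Poisson process Fock space representation, chaos expansion and covariance inequalities}, Probab. Theory Related Fields 150 (2011).

\bibitem[Le]{Le} G. Leibon, \emph{Random Delaunay triangulations, the Thurston--Andreev theorem, and metric uniformization}, arXiv:math/0011016.

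\bibitem[Me]{Me} P. Menotti, \emph{Group theoretical derivation of Liouville action for Regge surfaces}, arXiv:gr-qc/9707023.

\bibitem[MP]{MP} P. Menotti and P. P. Peirano, \emph{Faddeev--Popov determinant in 2-dimensional Regge gravity}, Phys. Lett. B 353 (1995).

\bibitem[Mi]{Mi} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Extremals of determinants of Laplacians}, J. Funct. Anal. 80 (1988).

\bibitem[Pe]{Pe} R. Penner, \emph{Weil--Petersson volumes}, J. Differential Geom. 35 (1992).

\bibitem[PY]{PY} M. Penrose and J. Yukich, \emph{Weak laws of large numbers in geometric probability}, Ann. Appl. Probab. 13 (2003).

\bibitem[Po]{Po} A. Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).

\bibitem[Ra]{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

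\bibitem[Sa]{Sa} P. Sarnak, \emph{Determinants of Laplacians}, Comm. Math. Phys. 110 (1987).

\bibitem[Wi]{Wi} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).

\end{thebibliography}

\end{document}
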